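\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}

\title{Minimum cuts of weighted planar graphs in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minimum cut of an undirected planar graph with non-negative edge weights can be found in time $O(n\log\log n)$ by an algorithm of \L\k{a}cki and Sankowski. For unweighted planar graphs Chang and Lu achieved linear time.

We give a deterministic linear-time algorithm for arbitrary non-negative weights. It works in every proper minor-closed class, and it only adds and compares weights. By duality, a shortest cycle of a weighted planar graph can be found in linear time. For every fixed $k$, the same algorithm finds a minimum $k$-cut of a weighted graph on a fixed surface in linear time.
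\end{abstract}

\section{Introduction}

In a {\em weighted graph} every edge $e$ has a real weight $w(e)\ge0$. A {\em cut} is a partition of the vertex set into two non-empty parts, and its weight is the total weight of the edges between the parts. In 2011 \L\k{a}cki and Sankowski~\cite{LacSan}, improving on~\cite{ChaFakNan,INSW}, obtained the following bound.

\begin{theorem}
\label{known}
A minimum cut of a weighted planar graph on $n$ vertices can be found in time $O(n\log\log n)$.
\end{theorem}

Chang and Lu~\cite{ChaLu} showed that linear time suffices when all weights are equal. To our knowledge, Theorem~\ref{known} has not been improved for general weights, and the existence of a linear-time algorithm has remained open.

A natural plan is to contract edges, as one does for minimum spanning trees of planar graphs~\cite{CheTar}. If a cut of weight $\delta$ is already known, then we may contract any edge whose ends are separated by no lighter cut. The trouble is that this condition involves the entire graph. Nagamochi and Ibaraki~\cite{NagIba} use a search of the whole graph, which may yield a single contraction. Padberg and Rinaldi~\cite{PadRin} have local tests, but these need not apply to any edge. We show that a suitable local test always applies to a constant fraction of the graph, and deduce the following.

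\begin{theorem}
\label{main}
For every proper minor-closed class $\mathcal G$, a minimum cut of a weighted graph from $\mathcal G$ can be found in deterministic linear time. In particular, this holds for planar graphs.
\end{theorem}

\begin{corollary}
\label{girth}
A cycle of minimum weight in a weighted planar graph can be found in deterministic linear time.
\end{corollary}

A {\em $k$-cut} is a partition of the vertex set into $k$ non-empty parts. Its weight is again the total weight of the edges between different parts.

\begin{theorem}
\label{kcut}
For every integer $k\ge2$ and every surface $\Sigma$, a minimum $k$-cut of a weighted graph embeddable in $\Sigma$ can be found in deterministic linear time.
\end{theorem}

Our method comes from the linear-time algorithm of Dvo\v{r}\'ak, Kawarabayashi and Thomas~\cite{DKT} for $3$-coloring triangle-free planar graphs. They also need to identify vertices, and deciding whether an identification is safe seems to call for a dynamic data structure. They avoid it by using only ``secure'' configurations, in which so many vertices have bounded degree that safety can be verified in constant time, and they prove that these configurations are still unavoidable. We carry this idea over to cuts. Here a secure configuration is a bounded set of vertices of bounded degree that is much larger than its neighborhood. For every way in which a cut might divide the neighborhood, we compute the best way to divide the set, and we disregard the solutions that are too heavy to improve on a known cut. The main work is to prove that some edge is cut by none of the remaining solutions, whatever the weights are. That edge can be contracted. The constants in the proof are very large, and we do not claim that the algorithm is practical. It does not apply to directed graphs or to cuts separating two prescribed vertices.

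We next compare the theorems with the other bounds known to us. On a fixed surface a minimum cut can be found in time $O(n\log\log n)$, by work of Chambers, Erickson, Fox and Nayyeri~\cite{CEFN}. For other minor-closed classes one can use the algorithms for general graphs with $m$ edges. These take time $O(m\log^2n)$ with randomization~\cite{GMW}, improving on Karger~\cite{Kar}, and time $m(\log n)^{O(1)}$ without it~\cite{HLRW}. For fixed $k$, a minimum $k$-cut of a weighted graph can be found in randomized time $n^k(\log n)^{O(1)}$~\cite{GHLL}, and the problem is W[1]-hard with parameter $k$~\cite{DEFPR}. Kawarabayashi and Thorup~\cite{KawTho} solved it in linear time for {\em unweighted} graphs on a fixed surface. In that case an optimal solution has a bounded number of edges, which is not so in the presence of weights. We know of no earlier fixed-parameter algorithm for weighted planar graphs. Linearly many simultaneous reductions also underlie the recent linear-time algorithm for $4$-coloring planar graphs~\cite{IKMMTT}.

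Several other ideas are borrowed. Preserving the best cut for each partition of a set of terminals is the idea of mimicking networks~\cite{HKNR}. Even for planar graphs these may need exponential size~\cite{KPZ}, so it is essential to disregard heavy solutions. The closest relative of our Theorem~\ref{exists} is a result of Chalermsook et al.~\cite{CDK}, who preserve the terminal cuts with a bounded number of edges by a network of linear size. Lemma~\ref{findsecure} constructs a variant of the divisions of Frederickson~\cite{Fre}, and the proof of Lemma~\ref{split} resembles fractional cascading~\cite{ChaGui}. The use of tree packings for cuts follows~\cite{Kar,Tho}, and the rounding step in Lemma~\ref{forest} is the swap rounding of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}.

Graphs are finite, undirected and simple, except where stated. After a contraction we delete loops and merge parallel edges, adding their weights. For a set $X$ of vertices, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $d(X)$ is the total weight of the edges with exactly one end in $X$. The {\em degree} of a vertex is its number of neighbors, regardless of weights. Two disjoint sets of vertices are {\em adjacent} if an edge joins them. Two sets are {\em separated} if they are disjoint and not adjacent.

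\section{Safe edges}
\label{sec-safe}

For the rest of the paper we fix an integer $k\ge2$ and a class $\mathcal G$ such that either
\begin{itemize}
\item $k=2$ and $\mathcal G$ is a proper minor-closed class, or
\item $\mathcal G$ is the class of graphs embeddable in a fixed surface.
\end{itemize}
A {\em constant} is a number that depends only on $k$ and $\mathcal G$.

A {\em labeling} of a weighted graph $P$ is a map $\phi:V(P)\to\{1,\ldots,k\}$. It {\em cuts} an edge if the ends have different labels, and its {\em weight} $w(\phi)$ is the total weight of the edges it cuts. We regard $k$-cuts as surjective labelings.

A {\em network} is a triple $(P,K,\delta)$, where $P\in\mathcal G$ is a non-null weighted graph with linearly ordered vertex set, $K\subseteq V(P)$, $\delta>0$, and
\[
d(X)\ge\delta\quad\hbox{for every non-empty }X\subseteq V(P)-K.
\]
The vertices in $K$ are {\em terminals}. Since $d(V(P))=0$, there is at least one terminal.

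Two labelings of $P$ are {\em equivalent} if they agree on $K$ and use the same set of labels on $V(P)$. A labeling is {\em canonical} if it is lexicographically first among the labelings of minimum weight in its equivalence class. A {\em witness} is a canonical labeling of weight less than $(k-1)\delta$. An edge of $P$ is {\em safe} if no witness cuts it.

Our first lemma says that canonical labelings are determined locally.

\begin{lemma}
\label{local}
Let $\phi$ and $\psi$ be canonical labelings in a network $(P,K,\delta)$, and let $S\subseteq V(P)-K$. If $\phi$ and $\psi$ agree on $N(S)$, and the sets $\phi(S)$ and $\psi(S)$ are equal, then $\phi$ and $\psi$ agree on $S$.
\end{lemma}

\begin{proof}
Let $\phi'$ equal $\psi$ on $S$ and $\phi$ elsewhere, and let $\psi'$ equal $\phi$ on $S$ and $\psi$ elsewhere. Then $\phi'$ is equivalent to $\phi$, and $\psi'$ to $\psi$. Since the labelings agree on $N(S)$, we have $w(\phi')+w(\psi')=w(\phi)+w(\psi)$. By minimality $w(\phi')=w(\phi)$ and $w(\psi')=w(\psi)$. Suppose that $\phi$ and $\psi$ differ on $S$, and let $v$ be the first vertex of $S$ where they do. By symmetry we may assume that $\psi(v)<\phi(v)$. Then $\phi'$ lexicographically precedes $\phi$, a contradiction.
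\end{proof}

For a weighted graph $G$ and $U\subseteq V(G)$, let $P_U$ be the subgraph with vertex set $U\cup N(U)$ whose edges are those with at least one end in $U$. We order its vertices arbitrarily. For $X\subseteq U$ the value of $d(X)$ is the same in $G$ and in $P_U$.

\begin{lemma}
\label{reduce}
Let $G\in\mathcal G$ be a weighted graph, let $\delta>0$, and let $\mathcal U$ be a family of pairwise separated subsets of $V(G)$. For each $U\in\mathcal U$ assume that $(P_U,N(U),\delta)$ is a network, and let $e_U$ be a safe edge of it. If $\phi$ is a $k$-cut of $G$ with $w(\phi)<(k-1)\delta$, then $G$ has a $k$-cut of weight at most $w(\phi)$ that cuts none of the edges $e_U$.
\end{lemma}

\begin{proof}
For each $U\in\mathcal U$ in turn, replace the restriction of the current labeling to $P_U$ by the canonical labeling equivalent to it. Only labels in $U$ change, and all edges incident with $U$ belong to $P_U$. Thus the weight does not increase, and by the definition of equivalence the labeling remains surjective. The new restriction has weight at most $w(\phi)$. It is therefore a witness, and does not cut $e_U$. The other members of $\mathcal U$ are disjoint from $V(P_U)$, so later steps do not change the labels of the ends of $e_U$.
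\end{proof}

\section{Graph representation}
\label{sec-repr}

We use two known properties of proper minor-closed classes. The first is due to Mader~\cite{Mad}. The second follows from the separator theorem of Alon, Seymour and Thomas~\cite{AST} by the recursion of Lipton and Tarjan~\cite{LipTar}.

\begin{theorem}
\label{sparse}
There is an integer $c\ge1$ such that $|E(H)|\le c|V(H)|$ for every $H\in\mathcal G$.
\end{theorem}

\begin{theorem}
\label{separator}
For every $\gamma>0$ there is an integer $s\ge1$ such that from every $H\in\mathcal G$ one can delete at most $\gamma|V(H)|$ vertices so that each remaining component has at most $s$ vertices.
\end{theorem}

The letter $c$ keeps this meaning throughout. The algorithm needs no embedding, and Theorem~\ref{separator} is used only in the analysis.

We work on a random access machine with words of $O(\log n)$ bits, on which two weights can be added or compared in unit time. A graph with $n$ vertices is stored by adjacency lists, with the vertices numbered $1,\ldots,n$. We need the following operations.
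\begin{itemize}
\item Given a bounded set $U$ of vertices of bounded degree, we can construct $P_U$ and compute the weights of all its labelings in constant time. Only the adjacency lists of the vertices in $U$ are read, so the degrees of the vertices in $N(U)$ do not matter.
\item In a graph of bounded maximum degree, we can list in constant time all connected vertex sets of bounded size that contain a given vertex.
\item Given at most $n$ subsets of $\{1,\ldots,n\}$ of bounded size, we can group the equal ones in time $O(n)$ by radix sort.
\item In a graph from $\mathcal G$ we can contract a given set of edges in time $O(n)$. We number the components formed by these edges, and merge parallel edges after a radix sort.
\end{itemize}

\section{The algorithm}
\label{sec-alg}

The algorithm rests on the following theorem, which is proved in Section~\ref{sec-correct}. The constant in it does not depend on the weights.

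\begin{theorem}
\label{exists}
There is an integer constant $C\ge1$ such that every network $(P,K,\delta)$ with $|V(P)|>C|K|$ has a safe edge.
\end{theorem}

Define
\[
c'=c(1+c+4^c),\quad \varepsilon=\frac1{12C},\quad
\Delta=\frac{2cc'}{\varepsilon},\quad \eta=\frac{\varepsilon}{\Delta},\quad
q=\frac c\varepsilon .
\]
Let $s$ be given by Theorem~\ref{separator} for $\gamma=\eta/(2\Delta)$, and let $r=qs$. Adapting the terminology of~\cite{DKT}, we call a vertex {\em big} if its degree exceeds $\Delta$, and {\em small} otherwise. A set $U$ of vertices is {\em secure} if
\begin{itemize}
\item all its vertices are small,
\item $|U|\le r$, and
\item $|U|>C|N(U)|$.
\end{itemize}
The first two conditions let us test safety in $P_U$ in constant time, and the third guarantees that a safe edge exists.

Secure sets need not be connected. For instance, in a large $K_{2,n}$ they consist of many vertices with the same two big neighbors. To assemble such sets we use a standard counting argument; compare~\cite{Gaj}.

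\begin{lemma}
\label{nbhd}
Let $G\in\mathcal G$, let $B\subseteq V(G)$, and let $\mathcal W$ be a family of disjoint connected subsets of $V(G)-B$. Then the sizes of the distinct sets of the form $N(W)\cap B$, where $W\in\mathcal W$, sum to at most $c'|B|$.
\end{lemma}

\begin{proof}
For each distinct non-empty set of this form choose one $W$ that yields it, and contract $W$ to a vertex. Let $J\in\mathcal G$ be the bipartite graph formed by the $p$ new vertices, the set $B$, and the edges between them. The sum in question is $|E(J)|$.

As long as some new vertex has two non-adjacent neighbors, contract it into one of them. Each step creates an edge inside $B$, so there are at most $c|B|$ steps. The neighborhoods of the surviving new vertices are distinct non-empty cliques of the resulting graph on $B$. That graph is $2c$-degenerate by Theorem~\ref{sparse}, and hence has at most $4^c|B|$ non-empty cliques. Thus $p\le(c+4^c)|B|$, and $|E(J)|\le c(|B|+p)\le c'|B|$.
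\end{proof}

\begin{lemma}
\label{findsecure}
Given a graph $G\in\mathcal G$ on $n$ vertices, we can find at least $n/(4r)$ pairwise separated secure sets in time $O(n)$.
\end{lemma}

\begin{proof}
Let $B$ be the set of big vertices. Then $|B|\le2cn/\Delta=\varepsilon n/c'$. In an induced subgraph $H$ of $G\setminus B$, call a non-empty set $W$ {\em loose} if it is connected, $|W|\le s$, and at most $\eta|W|$ edges of $H$ leave $W$.

If $H$ has $h>0$ vertices, then it has a loose set. Indeed, the vertices deleted in Theorem~\ref{separator} are incident with at most $\eta h/2$ edges. The remaining components have at least $h/2$ vertices in total, so one of them is loose.

Start with $H=G\setminus B$. While $H$ is non-null, choose a loose set $W$, add it to a family $\mathcal W$, and delete $W$ and all its neighbors from $H$. To do this in linear time we keep, as in~\cite{DKT}, a list of candidates that meets every loose set. At first the list contains all vertices of $H$. We take a vertex off the list and, if it is still in $H$, test in constant time whether it lies in a loose set. If it does, we process such a set, and append to the list the surviving neighbors of the deleted vertices. A set can become loose only if it contains one of these neighbors, so the list retains its property. In total at most $(\Delta+1)n$ entries are put on the list.

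The members of $\mathcal W$ are pairwise separated. Let $Z$ be the set of small vertices that belong to none of them. Then $|Z|\le\eta n$, and $N(W)\subseteq Z\cup B$ for all $W\in\mathcal W$.

Sort the sets $W\in\mathcal W$ into classes according to $N(W)\cap B$. Divide each class into groups of $q$ sets and at most one smaller group. Let $\mathcal U$ consist of the unions of the groups. Its members are pairwise separated sets of at most $r$ small vertices, and together they contain $n-|B|-|Z|\ge n/2$ vertices.

We estimate $\sum_{U\in\mathcal U}|N(U)|$. The vertices of $Z$ contribute at most $\Delta|Z|\le\varepsilon n$. A big neighbor of a group of $q$ sets is joined to it by at least $q$ edges, so the big neighbors of these groups contribute at most $cn/q=\varepsilon n$. By Lemma~\ref{nbhd} the big neighbors of the smaller groups contribute at most $c'|B|\le\varepsilon n$. The sum is therefore at most $3\varepsilon n=n/(4C)$.

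It follows that the members of $\mathcal U$ with $|U|\le C|N(U)|$ contain at most $n/4$ vertices in total. The other members are secure and contain at least $n/4$ vertices, so there are at least $n/(4r)$ of them.
\end{proof}

Given Theorem~\ref{exists}, the next algorithm proves Theorems~\ref{main} and~\ref{kcut}.

\begin{algorithm}
\label{alg}
Minimum $k$-cut.\\
{\em Input:} A weighted graph $G\in\mathcal G$ with $n\ge k$ vertices.\\
{\em Output:} A $k$-cut of $G$ of minimum weight.\\
{\em Running time:} $O(n)$.
\end{algorithm}

\begin{proof}[Description.]
If $n<8kr$, then we try all labelings. Otherwise let $t=\lceil n/(4r)\rceil$, so that $2k\le t\le n/2$. By Lemma~\ref{findsecure} we find pairwise separated secure sets $U_1,\ldots,U_t$. For each $i$ we find a non-empty set $X_i\subseteq U_i$ with $d(X_i)$ minimum. We renumber so that $d(X_1)\le\cdots\le d(X_{k-1})$ are the $k-1$ smallest of these values, which takes time $O(kt)$, and we put $\delta=d(X_{k-1})$.

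Let $\phi_0$ give label $i$ to $X_i$ for $i=1,\ldots,k-1$, and label $k$ to all other vertices. This is a $k$-cut, and $w(\phi_0)\le(k-1)\delta$. If $\delta=0$, then we return $\phi_0$.

Otherwise $(P_{U_i},N(U_i),\delta)$ is a network for each $i=k,\ldots,t$. It has a safe edge $e_i$ by Theorem~\ref{exists}, and we find one in constant time by listing all labelings of $P_{U_i}$. Let $G'\in\mathcal G$ be obtained by contracting $e_k,\ldots,e_t$. Each $e_i$ has an end in $U_i$, and no other $e_j$ is incident with that end. Hence these edges form a forest, $G'$ has $n-(t-k+1)$ vertices, and
\[
k\le|V(G')|\le\Bigl(1-\frac1{8r}\Bigr)n.
\]
We find a minimum $k$-cut of $G'$ recursively. It gives a $k$-cut $\phi_1$ of $G$ of the same weight, and we return the lighter of $\phi_0$ and $\phi_1$.

If $\phi_0$ is not a minimum $k$-cut, then the minimum weight is less than $(k-1)\delta$. By Lemma~\ref{reduce} some minimum $k$-cut of $G$ then cuts none of $e_k,\ldots,e_t$, and so $\phi_1$ is a minimum $k$-cut. Thus the output is correct. The work outside the recursive call takes time $O(n)$, and the number of vertices decreases geometrically, so the total time is $O(n)$.
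\end{proof}

\begin{proof}[Proof of Corollary~\ref{girth}.]
We treat each component separately and ignore those that are trees. Embed the component in the plane in linear time~\cite{HopTar}, and form its dual multigraph with the same weights. After deleting loops and merging parallel edges, apply Algorithm~\ref{alg} with $k=2$. Every cycle of the component corresponds to a cut of the dual of the same weight. Conversely, the cut that we found corresponds to a non-empty subgraph with all degrees even. Any cycle of that subgraph therefore has minimum weight.
\end{proof}

\section{Proof of correctness}
\label{sec-correct}

It remains to prove Theorem~\ref{exists}. A network may have exponentially many witnesses. We will divide it into $O(|K|)$ clusters and use Lemma~\ref{local} to show that the relevant witnesses have only a bounded number of restrictions to each cluster. For this the clusters must have few neighbors, which the first lemma arranges. Put $D=144c$.

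\begin{lemma}
\label{split}
Let $H\in\mathcal G$, and let $F$ be a forest on $V(H)$, not necessarily a subgraph of $H$, with maximum degree at most three and with $\nu$ components. Assume that the vertex set of every subtree of $F$ induces a connected subgraph of $H$. Then $V(H)$ can be partitioned into at most $2\nu$ vertex sets of subtrees of $F$, called clusters, so that every cluster with more than one vertex is adjacent in $H$ to at most $D$ other clusters.
\end{lemma}

\begin{proof}
Begin with the components of $F$ as clusters. Call a cluster {\em rich} if it is adjacent to at least $24c$ others. A rich cluster scores two points if it is a single vertex, and one point otherwise. Other clusters score nothing.

Suppose that a cluster $Q$ with more than one vertex is adjacent to $p>D$ others. For each of them, place a token on a vertex of $Q$ adjacent to it. Choose $v\in Q$ so that each component of $F[Q]\setminus v$ carries at most $p/2$ tokens. Replace $Q$ by $\{v\}$ and these components, of which there are at most three.

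A new cluster with at least $24c$ tokens is rich. If $v$ has that many, then $\{v\}$ scores two points. If not, then $v$ has fewer than $p/6$ tokens, so two of the components have more than $p/6>24c$ tokens each and are rich. In either case the new clusters score at least two points, whereas $Q$ scored one. All other rich clusters remain rich.

After $j$ such steps there are at most $\nu+3j$ clusters, and at least $j/2$ of them are rich. Contracting the clusters gives a minor of $H$, so Theorem~\ref{sparse} yields
\[
24c\cdot j/2\le2c(\nu+3j).
\]
Hence $j\le\nu/3$, and the process ends with at most $2\nu$ clusters.
\end{proof}

We first treat ordinary cuts. The theorem of Gomory and Hu~\cite{GomHu} states that for every weighted graph $P$ there is a tree on $V(P)$ such that, for each edge $xy$ of the tree, deleting $xy$ divides $V(P)$ into a cut of $P$ of minimum weight among those separating $x$ from $y$.

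\begin{lemma}
\label{two}
Theorem~\ref{exists} holds when $k=2$.
\end{lemma}

\begin{proof}
Let $(P,K,\delta)$ be a network with no safe edge, and let $m=|K|$. We must show that $|V(P)|=O(m)$. If $P$ has no edge, then $V(P)=K$, so assume that it has one.

\begin{itemize}
\item[(1)] {\em There is a forest $F$ on $V(P)$ with at most $7m$ components, each a path, such that the vertex set $I$ of every subpath with more than one vertex satisfies $I\cap K=\emptyset$ and $d(I)<2\delta$.}
\end{itemize}

\noindent
Take a Gomory--Hu tree of $P$, and contract those of its edges whose cuts have weight at least $\delta$. Let $R$ be the resulting tree. Its nodes are non-empty subsets of $V(P)$, which we call bags, and each of its edges gives a cut of weight less than $\delta$. No cut of weight less than $\delta$ separates two vertices of one bag. Since every edge of $P$ is cut by a witness, the bags are independent sets of $P$. In particular, $R$ has at least two nodes.

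Let $Y$ be a bag of degree $j$ in $R$. Every edge of $P$ leaving $Y$ crosses the cut given by an edge of $R$ incident with $Y$. As $Y$ is independent,
\[
\sum_{v\in Y}d(\{v\})=d(Y)<j\delta .
\]
Hence $Y$ contains fewer than $j$ non-terminals. In particular, every leaf of $R$ contains a terminal.

Call a bag {\em special} if it contains a terminal or has degree at least three. There are at most $m$ leaves, and hence at most $2m$ special bags. Every other bag has degree two and consists of one non-terminal. Suppressing these other bags gives a tree on the special bags. Thus the degrees of the special bags sum to less than $4m$, and the other bags form fewer than $2m$ paths of $R$. Consequently the special bags contain at most $5m$ vertices in total.

Let $F$ consist of those paths, viewed as paths on vertices of $P$, together with the vertices of the special bags as isolated vertices. A subpath $I$ of one of the paths is joined to the rest of $R$ by exactly two edges. Every edge of $P$ leaving $I$ crosses one of the two corresponding cuts, and so $d(I)<2\delta$. Thus (1) holds.
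\medskip

Each set $I$ as in (1) induces a connected subgraph of $P$, since every component of $P[I]$ contributes at least $\delta$ to $d(I)$. We may therefore apply Lemma~\ref{split} to $P$ and $F$, and obtain at most $14m$ clusters.

A labeling is {\em light} on a cluster $I$ if the edges of $P[I]$ that it cuts have total weight less than $\delta/4$, and {\em heavy} on $I$ otherwise. A witness is heavy on at most three clusters, and each of them has more than one vertex.

\begin{itemize}
\item[(2)] {\em The labelings that are light on a cluster $I$ have at most four different restrictions to $I$.}
\end{itemize}

\noindent
We may assume that $|I|>1$. Suppose that two labelings that are light on $I$ give different partitions of $I$ into two non-empty parts. Their common refinement has at least three parts, and the edges between its parts have total weight less than $\delta/2$. Summing $d$ over the parts, we get $3\delta\le d(I)+2\cdot\delta/2<3\delta$, which is impossible. So at most one such partition occurs. It gives two restrictions, and there are two constant ones. This establishes (2).

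\begin{itemize}
\item[(3)] {\em There is a constant $M$ such that the witnesses have at most $M$ different restrictions to each cluster $I$.}
\end{itemize}

\noindent
By (2) we need only consider a witness $\phi$ that is heavy on $I$. Consider the adjacency graph of the clusters on which $\phi$ is heavy. Let $\mathcal S$ be its component containing $I$, and let $S$ be the union of the clusters in $\mathcal S$. By (1), $S$ contains no terminal.

The family $\mathcal S$ is connected and has at most three members, each adjacent to at most $D$ clusters. Hence, given $I$, it can be chosen in a bounded number of ways. The set $N(S)$ is covered by the at most $3D$ clusters outside $\mathcal S$ that are adjacent to a member of $\mathcal S$, and $\phi$ is light on all of them. By (2) there are at most $4^{3D}$ possibilities for the restriction of $\phi$ to $N(S)$. Also $\phi(S)=\{1,2\}$. By Lemma~\ref{local} these data determine $\phi$ on $S$, and (3) follows.
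\medskip

Let $I$ be a cluster with more than one vertex. Every edge of $P[I]$ is cut by one of the restrictions in (3), and each of them cuts edges of total weight less than $\delta$. So the edges of $P[I]$ have total weight at most $M\delta$, and
\[
\delta|I|\le\sum_{v\in I}d(\{v\})\le2M\delta+d(I)<(2M+2)\delta .
\]
We conclude that $|V(P)|\le14(2M+2)m$.
\end{proof}

For larger $k$ a witness may weigh more than $\delta$, and the proof of (1) breaks down. Instead we use a spanning forest of which many witnesses cut few edges.

Nash-Williams~\cite{NW} and Tutte~\cite{Tut} proved that every $2L$-edge-connected multigraph has $L$ edge-disjoint spanning trees. Consequently, if every cut of a weighted graph has weight at least $\lambda>0$, then there is a probability distribution on its spanning trees under which each edge $e$ appears with probability at most $2w(e)/\lambda$. To see this, replace $e$ by $\lceil2Lw(e)/\lambda\rceil$ parallel edges, choose one of the $L$ trees uniformly, and pass to a convergent subsequence as $L\to\infty$.

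\begin{lemma}
\label{forest}
Let $(P,K,\delta)$ be a network, and for each $e\in E(P)$ let $\phi_e$ be a labeling of weight less than $(k-1)\delta$. Then $P$ has a spanning forest $T$ with at most $2|K|$ components such that, for at least half of the edges $e$ of $T$, the labeling $\phi_e$ cuts at most $16k$ edges of $T$.
\end{lemma}

\begin{proof}
Start with the partition of $V(P)$ into one part. While the subgraph induced by some part has a cut of weight less than $\delta/4$, divide the part along that cut. Suppose that this ends with $\nu$ parts. The edges between parts have total weight at most $(\nu-1)\delta/4$, and at least $\nu-|K|$ parts contain no terminal. Summing $d$ over the parts gives $(\nu-|K|)\delta\le(\nu-1)\delta/2$, and hence $\nu\le2|K|$.

By a {\em base} we mean a set of edges consisting of one spanning tree of each part. Every base has $b=|V(P)|-\nu$ edges. Apply the remark above to each part with $\lambda=\delta/4$. We obtain a convex combination $x=\sum_ip_i{\bf1}_{T_i}$ of characteristic vectors of bases, with all $p_i>0$, such that $x_e\le8w(e)/\delta$ for every edge $e$.

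Let $a_{ef}=1$ if $f\ne e$ and $\phi_e$ cuts $f$, and let $a_{ef}=0$ otherwise. Define $A(y)=\sum_{e,f}a_{ef}y_ey_f$. Then
\[
A(x)\le\sum_ex_e\cdot\frac{8w(\phi_e)}{\delta}\le8(k-1)b.
\]

We round $x$ to a base without increasing $A$. Suppose that $T_1\ne T_2$, and choose $e\in T_1-T_2$. The path of $T_2$ between the ends of $e$ has an edge $f$ joining the two trees created by deleting $e$ from $T_1$. Then $f\notin T_1$, and both $T_1-e+f$ and $T_2-f+e$ are bases. Replacing $T_1$ by the former, or $T_2$ by the latter, moves $x$ in opposite directions along the line $x+z({\bf1}_e-{\bf1}_f)$. On this line $A$ is a concave function of $z$, because the coefficient of $z^2$ is $-a_{ef}-a_{fe}$. So one of the two replacements does not increase $A$, and we make it. This decreases $|T_1-T_2|$. When $T_1=T_2$ we merge the two terms and continue with another pair.

In the end we have a single base $T$ with $A({\bf1}_T)\le8(k-1)b$. Thus, on average over $e\in T$, the labeling $\phi_e$ cuts at most $8(k-1)$ edges of $T-e$. For at least half of the edges $e\in T$ it cuts at most $16(k-1)$ of them, and hence at most $16k$ edges of $T$.
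\end{proof}

The forest $T$ may have vertices of large degree, so Lemma~\ref{split} does not apply to it directly. This is the only reason why we need a surface.

\begin{lemma}
\label{many}
Theorem~\ref{exists} holds when $\mathcal G$ is the class of graphs embeddable in a surface $\Sigma$.
\end{lemma}

\begin{proof}
Let $(P,K,\delta)$ be a network with no safe edge, let $m=|K|$, and let $\ell=16k$. For each edge $e$ choose a witness $\phi_e$ that cuts $e$, and let $T$ be as in Lemma~\ref{forest}. Call a witness {\em thin} if it cuts at most $\ell$ edges of $T$, and call an edge $e$ of $T$ {\em good} if $\phi_e$ is thin. There are at least $(|V(P)|-2m)/2$ good edges. We show that there are only $O(m)$.

Draw $P$ in $\Sigma$. Inside a small disk around each vertex $v$, replace $v$ by a path $L_v$ with one vertex for each edge incident with $v$, and attach these edges in their cyclic order. (If $v$ is isolated, then $L_v$ is a single vertex.) The resulting graph $H$ belongs to $\mathcal G$ and has maximum degree at most three. We extend each labeling of $P$ to $H$ by giving all of $L_v$ the label of $v$.

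The edges of $T$ and the paths $L_v$ form a spanning forest $F_0$ of $H$ with at most $2m$ components. For each terminal $v$, choose one vertex of $L_v$ and delete the edges of $F_0$ incident with it. This leaves a forest with at most $5m$ components, to which we apply Lemma~\ref{split}. We obtain at most $10m$ clusters, each inducing a subtree of $F_0$. Hence any two clusters are joined by at most one edge of $F_0$, and fewer than $10m$ edges of $F_0$ join different clusters.

Let $Q$ be a cluster with more than one vertex. A vertex $v$ of $P$ is {\em inner} for $Q$ if $L_v$ lies within $Q$. It is a {\em border vertex} of $Q$ if $L_v$ meets $Q$ but does not lie within it. No terminal is inner for $Q$, because one vertex of its path is a cluster by itself. Each border vertex $v$ gives an edge of $L_v$ leaving $Q$, and these edges lead to distinct clusters. Thus $Q$ has at most $D$ border vertices.

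\begin{itemize}
\item[(4)] {\em There is a constant $M'$ such that the thin witnesses have at most $M'$ different non-constant restrictions to each cluster $Q$.}
\end{itemize}

\noindent
Let $\phi$ be a thin witness that is not constant on $Q$. Every cluster on which $\phi$ is not constant contains an edge of $T$ cut by $\phi$. So there are at most $\ell$ such clusters, and each is adjacent to at most $D$ clusters. Let $\mathcal S$ be the component containing $Q$ of the adjacency graph of the clusters on which $\phi$ is not constant. Let $S\subseteq V(P)-K$ be the set of vertices that are inner for a member of $\mathcal S$. We record
\begin{itemize}
\item the family $\mathcal S$,
\item the labels of the at most $\ell D$ border vertices of its members,
\item the constant value of $\phi$ on each of the at most $\ell D$ clusters outside $\mathcal S$ that are adjacent to a member of $\mathcal S$, and
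\item the set $\phi(S)$.
\end{itemize}
Given $Q$, the number of possible records is bounded in terms of $k$ and $D$.

Let $u\in N(S)$, the neighborhood being taken in $P$. Then $L_u$ meets a cluster $Q'$ that belongs to $\mathcal S$ or is adjacent to a member of $\mathcal S$. If $Q'\in\mathcal S$, then $u$ is a border vertex of $Q'$, since $u\notin S$. Otherwise $\phi(u)$ is the value of $\phi$ on $Q'$. In both cases the record determines $\phi(u)$. By Lemma~\ref{local} it therefore determines $\phi$ on $S$. Every vertex of $Q$ lies on the path of an inner vertex or a border vertex of $Q$, so the record determines $\phi$ on $Q$. This gives (4).
\medskip

A good edge with both ends in a cluster $Q$ is cut by one of the restrictions in (4), and each of them cuts at most $\ell$ edges of $T$. Counting also the edges between clusters, we find at most $10m(\ell M'+1)$ good edges. Therefore $|V(P)|\le2m+20m(\ell M'+1)$.
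\end{proof}

\begin{proof}[Proof of Theorem~\ref{exists}.]
Lemmas~\ref{two} and~\ref{many} cover the two possibilities for $k$ and $\mathcal G$ listed at the beginning of Section~\ref{sec-safe}.
\end{proof}

\end{document}
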